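# The Larson-Sweedler theorem for C\*-bialgebras

Claude

*Autonomous unpublished manuscript*

**Abstract**

By the Larson-Sweedler theorem, faithful integrals turn a bialgebra into a Hopf algebra. This remains true for multiplier bialgebras and for von Neumann bialgebras, with no counit and no density assumption. We show that it is false for C\*-bialgebras. There is a separable C\*-algebra with a coproduct and a faithful trace, invariant on both sides, that is not a locally compact quantum group. So the density conditions of Kustermans and Vaes do not follow from their other axioms.

We also determine when the theorem does hold inside the von Neumann algebra of a Lie group. This happens exactly when the identity component is amenable.

The companion question for coactions goes back to Landstad, and we answer it completely. All reduced coactions of a second countable locally compact group are non-degenerate if and only if its amenable radical is open.

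## 0. Introduction

The subject of this paper is the *Larson-Sweedler theorem* in the setting of *C\*-algebras*. We begin with the settings where the theorem is known.

i) A finite-dimensional *bialgebra* with a faithful integral has an antipode [L-S]. The same holds for weak bialgebras [Ve].

ii) For algebras *without an identity*, the theorem is proved in [VD-W] for multiplier Hopf algebras, and by Kahng and Van Daele [K-VD] for weak multiplier Hopf algebras. The counit is replaced there by the assumption that the coproduct is *full*, which means that its legs span the algebra. For multiplier Hopf algebras, even fullness follows from the existence of faithful left and right integrals [VD].

iii) A *von Neumann algebra* with a coproduct and faithful left and right Haar weights is a locally compact quantum group. Again, density of the legs is a consequence and not an axiom [K-V2].

iv) Now let $A$ be a *C\*-algebra* with a coproduct $\Delta:A\to M(A\otimes A)$. Definition 4.1 of [K-V1] asks for a faithful left invariant weight and a right invariant weight, both approximately KMS. It also asks for the *density conditions*
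$$A=[(\iota\otimes\omega)\Delta(a)\mid a\in A,\ \omega\in A^*]=[(\omega\otimes\iota)\Delta(a)\mid a\in A,\ \omega\in A^*],\tag{0.1}$$
where square brackets denote the closed linear span. This is the C\*-version of fullness.

The algebraic theorem in [K-VD] was developed as a model for the operator algebraic theory. In view of ii) and iii), one expects the invariant weights to force (0.1). That statement would be the Larson-Sweedler theorem for C\*-bialgebras. To our knowledge, it has been neither proved nor disproved.

There is an older question of the same kind. A coaction of a locally compact group is called *non-degenerate* if its slices span the algebra. This condition was introduced in [La] and is a standard hypothesis in crossed product duality. It is automatic for amenable groups and, for reduced coactions, for discrete groups. As far as we know, no degenerate coaction has been given.

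We prove the following.

- The density conditions (0.1) are *not* a consequence of the other axioms. They can fail when $A$ is separable, $\Delta$ is cocommutative and the Haar weight is a trace (Theorem 1.5).
- For C\*-bialgebras inside the von Neumann algebra of a Lie group, they are automatic if and only if the identity component is amenable (Theorem 2.8).
- For a second countable locally compact group, every reduced coaction is non-degenerate if and only if the amenable radical is open (Theorem 3.3).

*Content of the paper*

In *Section* 1 we study C\*-bialgebras inside a group von Neumann algebra and give the counterexample. It rests on one observation. For a semisimple Lie group, the coproduct maps the whole group von Neumann algebra into the multiplier algebra of $C_r^*(G)\otimes C_r^*(G)$. This section can be read on its own.

In *Section* 2 we prove the Larson-Sweedler theorem when the amenable radical is open, and we disprove it under a weak decay condition. Every Lie group falls under one of these two cases.

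*Section* 3 deals with coactions. In *Section* 4 we discuss the results and say what remains open. *Appendix* A contains the estimates on convolution operators used in Section 2.

*Conventions and notations*

Throughout, $G$ is a second countable locally compact group with a left Haar measure. Its amenable radical is its largest closed normal amenable subgroup. We write $\lambda$ for the left regular representation, $L(G)$ for the group von Neumann algebra and $C$ for $C_r^*(G)$. The coproduct on $L(G)$ is given by $\Delta(\lambda_s)=\lambda_s\otimes\lambda_s$. It satisfies $[\Delta(C)(1\otimes C)]=C\otimes C$.

The symbol $\otimes$ denotes the *minimal* tensor product, also for closed subspaces. Multiplier algebras are realized as idealizers on the underlying Hilbert spaces. We often use the following fact.

(S) If $z\in X\otimes Y$ and a bounded net $(\omega_i)$ converges weak\* on $Y$, then $(\iota\otimes\omega_i)(z)$ converges in norm.

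The Fourier algebra $A(G)$ is the predual of $L(G)$, and $A_c(G)=A(G)\cap C_c(G)$ is dense in it. For $u\in A(G)$ and $x\in L(G)$ we put $u\cdot x=(\iota\otimes u)\Delta(x)$.

Let $\varphi$ be the Plancherel weight and $\mathfrak N=\{x\mid\varphi(x^*x)<\infty\}$. The elements of $\mathfrak N$ are the bounded convolution operators $\lambda(f)$ with $f\in L^2(G)$. We have $\varphi(\lambda(f)^*\lambda(f))=\|f\|_2^2$ and $x\lambda(f)=\lambda(xf)$ for $x\in L(G)$. Each such $\lambda(f)$ is the strong limit of a bounded sequence $\lambda(f_n)$, with $f_n\in C_c(G)$ and $f_n\to f$ in $L^2(G)$. It follows that
$$v(\lambda(f))=\int vf\qquad\text{and}\qquad v\cdot\lambda(f)=\lambda(vf)\in C\qquad\text{for } v\in A_c(G).\tag{0.2}$$

Finally, $\mathcal P$ is the cone of operators $\lambda(f)$ with $f\in C_c(G)$ and $f\ge0$. We write $\lambda(f)\preceq\lambda(h)$ if $0\le f\le h$. These operators, like the $\lambda_s$, preserve positive functions. So the norm of a product of such operators is monotone for $\preceq$ in each factor from $\mathcal P$. The same holds on $G\times G$.

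*Various references*

For the Fourier algebra see [E], and for the Plancherel weight see Chapters VI and VII of [T]. The closest earlier result on (0.1) is in [B-M-T]. There it is shown that a unital C\*-bialgebra with a faithful Haar state and a bounded counit is a compact quantum group.

Non-degeneracy of coactions is proved for amenable groups in [La] and [Ka], and for reduced coactions of discrete groups in [B-S]. For the status of the general question see Appendix A of [E-K-Q-R] and [K-Q].

The pointwise domination arguments go back to Herz [H]. The decay of matrix coefficients is taken from [C-H-H]. The boundary argument in Lemma 3.2 is adapted from [K-R], which builds on [B-K-K-O].

## 1. C\*-bialgebras with integrals

We look for C\*-bialgebras whose von Neumann algebra is $L(G)$.

**1.1 Definition** A *C\*-form* of $L(G)$ is a $\sigma$-weakly dense C\*-subalgebra $A\subseteq L(G)$ such that

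i) $\Delta(A)(1\otimes A)\subseteq A\otimes A$,

ii) $[\Delta(A)(A\otimes A)]=A\otimes A$,

iii) $A\cap\mathfrak N$ is norm dense in $A$.

Condition i) is the usual requirement on a coproduct for an algebra without identity. Since $\Delta$ is cocommutative, it also holds in the other leg. By i) and ii), $\Delta$ restricts to a non-degenerate coassociative $*$-homomorphism $A\to M(A\otimes A)$. The algebra $C$ is a C\*-form.

**1.2 Proposition** Let $A$ be a C\*-form.

i) Both closed spans in (0.1) are equal to $[A(G)\cdot A]=C$. Moreover $C\subseteq A=[CA]$.

ii) The restriction of $\varphi$ to $A$ is a faithful, densely defined, lower semicontinuous, approximate KMS weight. It is left and right invariant.

So $(A,\Delta)$ satisfies all the axioms of [K-V1] except possibly (0.1), and (0.1) holds if and only if $A=C$.

**Proof**: i) By (0.2) and density we have $A(G)\cdot A\subseteq C$. Suppose that $\mu\in C^*$ vanishes on $A(G)\cdot A$, and put $u(s)=\mu(\lambda_s)$. For $v\in A_c(G)$ we have $uv\in A_c(G)$, and (0.2) gives $(uv)(a)=\mu(v\cdot a)=0$ for $a\in A\cap\mathfrak N$. These elements are $\sigma$-weakly dense, so $uv=0$ for all $v$ and $\mu=0$. Hence $[A(G)\cdot A]=C$.

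Every $\omega\in A^*$ has the form $\omega'(\,\cdot\,b)$ with $\omega'\in A^*$ and $b\in A$. So
$$(\iota\otimes\omega)\Delta(a)=(\iota\otimes\omega')(\Delta(a)(1\otimes b))\in A.$$
The functional $\omega'$ is a weak\* limit of a bounded net of normal functionals. By (S), this slice lies in $[A(G)\cdot a]$. Thus the slices span $C$, and $C\subseteq A$. Slicing condition 1.1.ii) gives $A=[CA]$.

ii) The restriction is faithful and lower semicontinuous because $\varphi$ is faithful and normal. It is densely defined by 1.1.iii). Its GNS space is $L^2(G)$, in which the right bounded vectors $C_c(G)$ are dense. This is the approximate KMS condition.

Let $\omega$ be a positive functional on $A$, with GNS representation $\pi$ and cyclic vector $\xi$. By i), $\pi$ is non-degenerate on $C$. Take an orthonormal basis $(e_j)$ and put $\omega_j=\langle\pi(\,\cdot\,)\xi,e_j\rangle$ and $u_j(s)=\omega_j(\lambda_s)$. Then $\sum_j|u_j(s)|^2=\omega(1)$ for all $s$.

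For $b=\lambda(f)\in A\cap\mathfrak N$, put $z_j=(\omega_j\otimes\iota)\Delta(b)$. For $v\in A_c(G)$ we get $v(z_j)=\omega_j(v\cdot b)=\int vu_jf$. So $z_j=\lambda(u_jf)$. We have $(\omega\otimes\iota)\Delta(b^*b)=\sum_jz_j^*z_j$ in the strong topology, and therefore
$$\varphi((\omega\otimes\iota)\Delta(b^*b))=\sum_j\|u_jf\|_2^2=\omega(1)\varphi(b^*b).$$
This is left invariance. Right invariance follows by cocommutativity. $\square$

New C\*-forms come from elements whose coproduct is a multiplier.

**1.3 Proposition** Let $a\in L(G)$ be self-adjoint with $\Delta(a)\in M(C\otimes C)$. Let $B$ be the C\*-algebra generated by $1$, $a$ and $C$. Then $A=[CBC]$ is a separable C\*-form. If $cac\notin C$ for some $c\in C$, then $A\neq C$.

**Proof**: The space $A$ is a separable C\*-algebra, and $C\subseteq A=[CA]$. We have $\Delta(B)\subseteq M(C\otimes C)$ and $\Delta(C)(1\otimes C)\subseteq C\otimes C$. Hence $\Delta(A)(1\otimes C)\subseteq C\otimes C$, and so $\Delta(A)(1\otimes A)\subseteq C\otimes A$.

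Condition 1.1.ii) follows from $[\Delta(C)(C\otimes C)]=C\otimes C$ and $A=[CA]$. The elements $cb\lambda(k)$, with $c\in C$, $b\in B$ and $k\in C_c(G)$, lie in $\mathfrak N$ and span a dense subspace of $A$. The last statement holds because $cac\in A$. $\square$

Now let $G$ be a connected semisimple Lie group with finite centre. Let $K$ be a maximal compact subgroup and $p=\int_K\lambda_k\,dk$. Harish-Chandra's function $\Xi$ is bounded, vanishes at infinity and belongs to $L^{2+\varepsilon}(G)$ for all $\varepsilon>0$. Moreover $\|p\lambda_gp\|\le\Xi(g)$ for all $g$. See [G-V] and Theorem 2 of [C-H-H].

Every $c\in\mathcal P$ is dominated by some $c_1\in\mathcal P$ with $pc_1=c_1$. Hence
$$\|c^*\lambda_gc\|\le\|c_1\|^2\,\Xi(g)\qquad\text{for all } g\in G.\tag{1.1}$$

**1.4 Proposition** For such a group, $\Delta(L(G))\subseteq M(C\otimes C)$.

**Proof**: Let $c\in\mathcal P$ and $d=c\otimes c$. By (1.1), the function $g\mapsto\|c^*\lambda_gc\|^2$ has a finite $L^2$-norm $\kappa$. For $F\in C_c(G)$ we have
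$$d^*\Delta(\lambda(F))d=\int F(g)\,(c^*\lambda_gc)\otimes(c^*\lambda_gc)\,dg.$$
So $\|d^*\Delta(\lambda(F))d\|\le\kappa\|F\|_2$. By approximation, this holds for all $\lambda(F)\in\mathfrak N$. Apply it to $y^*y=\lambda(y^*f)$, where $y=\lambda(f)\in\mathfrak N$. We find
$$\|\Delta(y)d\|^2\le\kappa\,\|y\|\,\|f\|_2.\tag{1.2}$$

Let $x\in L(G)$ and $k\in C_c(G)$. Choose a bounded sequence $x_n\in C$ that converges strongly to $x$. Then $(x_n-x)\lambda(k)=\lambda((x_n-x)k)$ and $\|(x_n-x)k\|_2\to0$. By (1.2), $\Delta(x_n\lambda(k))d\to\Delta(x\lambda(k))d$ in norm. So
$$\Delta(x)\Delta(\lambda(k))d\in C\otimes C.$$
Multiply on the right by an element of $C\otimes C$, and let $c$ and $\lambda(k)$ run through an approximate identity. This gives $\Delta(x)(C\otimes C)\subseteq C\otimes C$. The same holds for $x^*$. $\square$

We arrive at the counterexample.

**1.5 Theorem** There are a separable C\*-algebra $A$, a non-degenerate coassociative $*$-homomorphism $\Delta:A\to M(A\otimes A)$ and a trace $\varphi$ on $A$ with the following properties.

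i) Both $\Delta(A)(1\otimes A)$ and $\Delta(A)(A\otimes1)$ are contained in $A\otimes A$.

ii) The trace $\varphi$ is faithful, densely defined, lower semicontinuous, left invariant and right invariant.

iii) Both density conditions in (0.1) fail.

**Proof**: Take $G=SL_2(\mathbb C)$ and $K=SU(2)$. The group is unimodular, so the Plancherel weight is a trace. The spherical transform identifies $pL(G)p$ with $L^\infty([0,\infty),t^2dt)$ and $pCp$ with $C_0([0,\infty))$, see [G-V].

Let $a\in pL(G)p$ be the indicator function of $[0,1]$, and let $c\in pCp$ be a strictly positive function. Then $cac$ has a jump at $1$. So it is not in $pCp$, and hence not in $C$. By Proposition 1.4 we have $\Delta(a)\in M(C\otimes C)$. Now apply Propositions 1.3 and 1.2. $\square$

So $A$ is obtained from $C_r^*(G)$ by allowing one discontinuity along the spherical principal series.

## 2. The Larson-Sweedler theorem

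We now ask for which groups $C$ is the only C\*-form. We first treat the positive case, in a way that also applies to coactions.

*Groups with an open amenable radical*

Let $N$ be an open normal amenable subgroup of $G$, and let $T$ be a transversal for $G/N$ containing $e$. Choose unit vectors $\xi_i\in L^2(N)\subseteq L^2(G)$ such that $\|\lambda_n\xi_i-\xi_i\|\to0$ uniformly on compact subsets of $N$. Fix $c=\lambda(k)$ with $k\in C_c(N)$, $k\ge0$ and $\int k=1$. Because $N$ is normal, $c\lambda_t\xi_i-\lambda_t\xi_i\to0$ for all $t\in G$.

Let $H$ be a Hilbert space, $\mathcal M=B(H)\mathbin{\bar\otimes}L(G)$ and $\alpha=\iota\otimes\Delta$. For $x\in\mathcal M$ and $u\in A(G)$ we put $u\cdot x=(\iota\otimes u)\alpha(x)$. We write $H_r=H\otimes L^2(rN)$.

**2.1 Lemma** Let $x\in\mathcal M$, $\eta\in H_r$, $\eta'\in H_{r'}$ and $t,t'\in G$. Then
$$\lim_i\langle\alpha(x)(\eta\otimes\lambda_t\xi_i),\eta'\otimes\lambda_{t'}\xi_i\rangle=\begin{cases}\langle x\eta,\eta'\rangle&\text{if } r^{-1}tN=r'^{-1}t'N,\\0&\text{otherwise.}\end{cases}$$

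**Proof**: We have $\alpha(x)=W(x\otimes1)W^*$, where $(W\zeta)(s)=(1\otimes\lambda_s)\zeta(s)$ for $\zeta\in L^2(G;H\otimes L^2(G))$. For $s\in rN$ we have $s^{-1}t\in r^{-1}tN$. By dominated convergence,
$$W^*(\eta\otimes\lambda_t\xi_i)-\eta\otimes\lambda_{r^{-1}t}\xi_i\to0.$$
The same holds for $\eta'$ and $t'$. Finally, $\langle\lambda_s\xi_i,\lambda_{s'}\xi_i\rangle$ tends to $1$ if $sN=s'N$, and is $0$ otherwise. $\square$

For $t\in T$ put $\omega_i^t=\langle\,\cdot\,\xi_i,\lambda_t\xi_i\rangle$. By the lemma, $\omega_i^t\cdot x$ converges weakly to an element $x_t\in\mathcal M$. This is the part of $x$ that maps each $H_r$ into $H_{tr}$. For fixed $i$ the vectors $\lambda_t\xi_i$, with $t\in T$, are orthonormal. So for finitely many scalars $\varepsilon_t$ we have
$$\Big\|\sum_t\varepsilon_tx_t\Big\|\le\Big(\sum_t|\varepsilon_t|^2\Big)^{1/2}\|x\|.\tag{2.1}$$
The notation applies in particular to $H=\mathbb C$.

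**2.2 Proposition** i) If $\alpha(x)(1\otimes c)\in\mathcal M\otimes L(G)$, then $x_t\in[A(G)\cdot x]$ for all $t\in T$.

ii) Let $X\subseteq\mathcal M$ and $Y\subseteq L(G)$ be closed subspaces with $\alpha(X)(1\otimes c)\subseteq X\otimes Y$. Assume that $y_t\in C$ for all $y\in Y$ and $t\in T$. Then $X\subseteq[A(G)\cdot X]$.

**Proof**: i) The elements $(\iota\otimes\omega_i^t)(\alpha(x)(1\otimes c))$ lie in $A(G)\cdot x$ and converge weakly to $x_t$. A subnet of $(\omega^t_i)$ converges weak\* in $L(G)^*$. By (S), the convergence is in norm along this subnet.

ii) Let $y\in Y$. Then $y_t$ is a norm limit of operators $\lambda(f)$ with $f\in C_c(tN)$. If $r'N=trN$, then $\langle\lambda(f)\lambda_r\xi_i,\lambda_{r'}\xi_i\rangle\to\int f$. Hence the limit
$$\varepsilon_t(y)=\lim_i\langle y\lambda_r\xi_i,\lambda_{r'}\xi_i\rangle=\lim_i\langle y_t\lambda_r\xi_i,\lambda_{r'}\xi_i\rangle$$
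exists and does not depend on $r$ and $r'$. Bessel's inequality gives $\sum_t|\varepsilon_t(y)|^2\le\|y\|^2$.

Define isometries $V_i$ by $V_i\eta=\eta\otimes\lambda_r\xi_i$ for $r\in T$ and $\eta\in H_r$. For $b\in X$ and $y\in Y$, comparing matrix coefficients shows that
$$V_i^*(b\otimes y)V_i\to\sum_t\varepsilon_t(y)\,b_t\qquad\text{weakly}.$$
By (2.1) this series converges in norm. By i) its sum lies in $[A(G)\cdot X]$. The maps $V_i^*(\,\cdot\,)V_i$ are contractions, so they converge pointwise weakly to a contraction
$$E:X\otimes Y\to[A(G)\cdot X].$$
Lemma 2.1, with $t=r$ and $t'=r'$, gives $E(\alpha(x)(1\otimes c))=x$ for $x\in X$. $\square$

**2.3 Proposition** If the amenable radical of $G$ is open, then $C$ is the only C\*-form of $L(G)$.

**Proof**: Let $A$ be a C\*-form. By Proposition 1.2 we have $c\in A$, so $\Delta(A)(1\otimes c)\subseteq A\otimes A$. Proposition 2.2.i) gives $y_t\in[A(G)\cdot y]\subseteq C$ for $y\in A$. Then Proposition 2.2.ii), with $X=Y=A$, gives $A\subseteq[A(G)\cdot A]=C$. $\square$

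*Groups with the decay property*

In Section 1 we used an integrability estimate. A much weaker condition is enough.

**2.4 Definition** The group $G$ has the *decay property* if $\inf_{g\in G}\|c^*\lambda_gc\|=0$ for every $c\in\mathcal P$.

**2.5 Proposition** If a closed subgroup or a quotient of $G$ has the decay property, then so has $G$. In particular, $G$ has it if its identity component is not amenable.

**Proof**: Let $G_1$ be a closed subgroup with the property. The restriction of $\lambda$ to $G_1$ is a multiple of the regular representation of $G_1$. Given $c\in\mathcal P$, choose $c_1$ in a positive approximate identity of $C_c(G_1)$ such that $c_1c$ is close to $c$. Then, uniformly in $g\in G_1$, the number $\|c^*\lambda_gc\|$ is close to $\|c^*c_1^*\lambda_gc_1c\|$. This is at most $\|c\|^2\|c_1^*\lambda_gc_1\|$, which has infimum $0$.

Let $R$ be a closed normal subgroup. For $\xi\in L^2(G)$ put $\dot\xi(sR)=(\int_R|\xi(sr)|^2dr)^{1/2}$. Then $\|\dot\xi\|=\|\xi\|$, and the Cauchy-Schwarz inequality gives $|\langle\lambda_s\xi,\eta\rangle|\le\langle\lambda_{sR}\dot\xi,\dot\eta\rangle$. So the norm of an element of $\mathcal P$ is at most the norm of its image on $L^2(G/R)$. This proves the statement for quotients.

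A connected group is a compact extension of a Lie group. If it is not amenable, the Levi decomposition shows that it has a non-compact simple Lie group with trivial centre as a quotient. That quotient has the decay property by (1.1). $\square$

The decay property produces a state of $C$ that the coproduct cannot detect.

**2.6 Proposition** Assume that $G$ has the decay property. Then there are a state $\mu$ of $C$ and positive contractions $x_n\in C$ such that $\mu(x_n)\to1$ and $\Delta(x_n)\to0$ strictly in $M(C\otimes C)$.

**Proof**: Choose $c_1\preceq c_2\preceq\cdots$ in $\mathcal P$ such that every element of $\mathcal P$ is dominated by some $c_n$. Put $d_n=c_n\otimes c_n$. Let $b_1$ be the square of a self-adjoint element of $\mathcal P$ of norm one.

Given $b_n$, Proposition A.3 provides a self-adjoint $y_n\in\mathcal P$ of norm one with
$$\|(1-b_n)y_n\|\le4^{-n}\qquad\text{and}\qquad\|d_n^*\Delta(y_n)d_n\|\le4^{-n}.\tag{2.2}$$
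As $|\langle y_n\xi,\xi\rangle|\le\langle y_n|\xi|,|\xi|\rangle$, the spectrum of $y_n$ contains $1$. So $b_{n+1}=(\frac12(y_n+y_n^2))^2$ has norm one, and the construction continues.

For $t\in[-1,1]$ we have $1-t\le2(1-(\frac12(t+t^2))^2)$. So for a unit vector $\xi$,
$$\|(1-y_n)\xi\|\le2\|(1-b_{n+1})\xi\|\le2\cdot4^{-n-1}+2\|(1-y_{n+1})\xi\|.$$
For each $m$, choose a unit vector $\zeta_m$ with $\|(1-y_m)\zeta_m\|\le4^{-m}$. Downward induction gives $\|(1-y_n)\zeta_m\|\le4^{-n}$ for all $n\le m$. Let $\mu$ be a weak\* limit point in $C^*$ of the vector states of the $\zeta_m$. Then $\mu(y_n)\ge1-4^{-n}$ for all $n$. In particular, $\mu$ is a state.

By (2.2) and monotonicity, $(c\otimes c)^*\Delta(y_n)(c\otimes c)\to0$ for every $c\in\mathcal P$. Since $\mathcal P$ contains a bounded approximate identity of $C$, it follows that $\omega(\Delta(y_n))\to0$ for all $\omega\in(C\otimes C)^*$.

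Let $d\in C\otimes C$ be strictly positive. Then $\Delta(y_n)d\to0$ weakly in $C\otimes C$. By Mazur's theorem there are convex combinations $w_n$ of $y_n,y_{n+1},\dots$ with $\|\Delta(w_n)d\|\to0$. Thus $\Delta(w_n)\to0$ strictly, while $\mu(w_n)\to1$. Take $x_n=w_n^2$. $\square$

We use these elements to build an operator that oscillates near $\mu$.

**2.7 Proposition** Let $\mu$ and $(x_n)$ be as in Proposition 2.6. Then there is a self-adjoint $a\in L(G)$ such that $\Delta(a)\in M(C\otimes C)$ and $cac\notin C$ for some $c\in C$.

**Proof**: Since $\Delta(x)$ is unitarily conjugate to $x\otimes1$, we have $x_k\to0$ strongly. Let $d\in C\otimes C$ be strictly positive. Fix a metric for the weak\* topology on the states of $C$. The normal states of $L(G)$ are dense for this metric.

Start with $a_0=0$ and put
$$a_n=(1-x_{k_n})a_{n-1}(1-x_{k_n})+(-1)^nx_{k_n}^2.$$
Whatever the indices $k_n$ are, the $a_n$ are self-adjoint contractions in $C$. We choose $k_n$ and a normal state $\omega_n$ by induction. First take $k_n$ so large that $\mu(x_{k_n})>1-2^{-n}$ and
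$$\|\Delta(a_n-a_{n-1})d\|\le2^{-n},\qquad|\omega_j(a_n-a_{n-1})|\le2^{-n}\quad\text{for } j<n.$$
Then take $\omega_n$ within distance $2^{-n}$ of $\mu$, with $\omega_n(x_{k_n})>1-2^{-n}$.

The sequence $\Delta(a_n)$ converges strictly. Hence $a_n$ converges strongly to a self-adjoint contraction $a$ with $\Delta(a)\in M(C\otimes C)$. We have $\omega_n(a_n)-(-1)^n\to0$ and $|\omega_n(a-a_n)|\le2^{-n}$. So $\omega_n(a)-(-1)^n\to0$.

Let $c=x_k$ with $\mu(c)>15/16$. For large $n$, the Cauchy-Schwarz inequality gives
$$|\omega_n(a)-\omega_n(cac)|\le2\,\omega_n(1-c)^{1/2}\le\tfrac12.$$
So the sequence $\omega_n(cac)$ does not converge. But $\omega_n\to\mu$ on $C$. Therefore $cac\notin C$. $\square$

Together these results give the main theorem of this section.

**2.8 Theorem** Let $G$ be a second countable locally compact group.

i) If the amenable radical of $G$ is open, then every C\*-form of $L(G)$ is a locally compact quantum group.

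ii) If $G$ has the decay property, then $L(G)$ has a separable C\*-form for which the density conditions fail.

iii) If $G$ is a Lie group, then every C\*-form of $L(G)$ is a locally compact quantum group if and only if the identity component of $G$ is amenable.

**Proof**: Part i) follows from Propositions 2.3 and 1.2. Part ii) follows from Propositions 2.6, 2.7, 1.3 and 1.2. In a Lie group the identity component is open and normal. If it is amenable, i) applies. If it is not, ii) applies by Proposition 2.5. $\square$

## 3. Coactions

For coactions we have more freedom in the choice of the algebra, and the answer can be given for all groups.

**3.1 Definition** A *(reduced) coaction* of $G$ on a C\*-algebra $A$ is an injective $*$-homomorphism $\delta:A\to M(A\otimes C)$ such that
$$[\delta(A)(A\otimes C)]=A\otimes C,\qquad\delta(A)(1\otimes C)\subseteq A\otimes C,\qquad(\delta\otimes\iota)\delta=(\iota\otimes\Delta)\delta.$$
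It is *non-degenerate* if $A=[(\iota\otimes u)\delta(a)\mid a\in A,\ u\in A(G)]$.

By [Ka], non-degeneracy is equivalent to $[\delta(A)(1\otimes C)]=A\otimes C$.

We need the Furstenberg boundary $X$ of $G$. It is a compact $G$-space on which the action is minimal and strongly proximal. So the weak\* closure of the orbit of any probability measure contains all point masses. The kernel of the action is the amenable radical [F].

**3.2 Lemma** Assume that the amenable radical of $G$ is not open. For $c\in C$ and $\varepsilon>0$ there are $g_1,\dots,g_m\in G$ and $t_1,\dots,t_m\ge0$, with $\sum_it_i=1$, such that
$$\Big\|\sum_it_i\,\lambda_{g_i}^*c^*c\,\lambda_{g_i}\Big\|<\varepsilon.$$

**Proof**: Suppose not. The Hahn-Banach theorem gives a hermitian functional of norm at most one that is at least $\varepsilon$ on all these averages. Normalize its positive part and extend it to a state $\mu$ of $B(L^2(G))$. Then $\mu(\lambda_g^*c^*c\lambda_g)\ge\varepsilon$ for all $g$.

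Fix $x_0\in X$, and let $h\in C(X)$ act on $L^2(G)$ as multiplication by $s\mapsto h(sx_0)$. This representation is covariant for $\lambda$. Let $x\in X$. By strong proximality, the states $\mu(\lambda_g^*\,\cdot\,\lambda_g)$ have a weak\* limit point $\mu_x$ whose restriction to $C(X)$ is evaluation at $x$. We still have $\mu_x(c^*c)\ge\varepsilon$. So $\mu_x|_C$ is given by a continuous positive definite function $u$ with $u(e)>0$.

Let $f\in C_c(G)$ have its support $Z$ outside the stabilizer $G_x$. Choose $h\in C(X)$ with $0\le h\le1$ and $h(x)=1$, such that $\operatorname{supp}h$ is disjoint from $Z\operatorname{supp}h$. Then $h\lambda(f)h=0$. As $\mu_x(h)=1$, we get
$$\int fu=\mu_x(\lambda(f))=\mu_x(h\lambda(f)h)=0.$$
So $u$ vanishes outside $G_x$, and therefore $G_x$ is open.

This holds for every $x\in X$. Let $(U_n)$ be a basis of neighbourhoods of $e$. The closed sets $\{x\mid U_n\subseteq G_x\}$ cover $X$, so one of them has a non-empty interior $O$. By minimality, finitely many translates $g_jO$ cover $X$. Then $\bigcap_jg_jU_ng_j^{-1}$ acts trivially on $X$. So the amenable radical is open, a contradiction. $\square$

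**3.3 Theorem** For a second countable locally compact group $G$, the following are equivalent.

i) Every coaction of $G$ is non-degenerate.

ii) The amenable radical of $G$ is open.

iii) The algebra $C_r^*(G)$ has a tracial state.

If they fail, then $G$ has a degenerate coaction on a unital extension of $\mathbb C^2$ by a countable direct sum of matrix algebras.

**Proof**: The equivalence of ii) and iii) is proved in [K-R] and [F-S-W].

Assume ii). Let $\delta$ be a coaction on $A$, and represent $A$ faithfully and non-degenerately on $H$. In the notation of Section 2 we have $\delta(A)\subseteq\mathcal M$ and
$$\alpha(\delta(a))(1\otimes c)=(\delta\otimes\iota)(\delta(a)(1\otimes c))\in\delta(A)\otimes C.$$
Proposition 2.2.ii), with $X=\delta(A)$ and $Y=C$, gives $\delta(A)\subseteq[A(G)\cdot\delta(A)]$. Since $u\cdot\delta(a)=\delta((\iota\otimes u)\delta(a))$ and $\delta$ is isometric, i) follows.

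Now assume that ii) fails. Let $c\in C$ be strictly positive. Apply Lemma 3.2 with $\varepsilon=1/n$ to get $g_{n,i}$ and $t_{n,i}$ for $1\le i\le m_n$. By repeating an element, we may assume that $m_n\ge2$.

Let $q_n\in M_{m_n}(\mathbb C)$ be the projection onto the unit vector $\sum_it_{n,i}^{1/2}e_i$, and let $q=(q_n)_n$. Let $A_0$ be the $c_0$-direct sum of the algebras $M_{m_n}(\mathbb C)$, and put
$$A=A_0+\mathbb Cq+\mathbb C1.$$
This is a C\*-algebra on $\bigoplus_n\mathbb C^{m_n}$, and $q\notin A_0+\mathbb C1$. Define
$$U_n=\sum_ie_{ii}\otimes\lambda_{g_{n,i}},\qquad U=\bigoplus_nU_n,\qquad\delta(a)=U(a\otimes1)U^*.$$

Clearly $\delta(A_0)(1\otimes C)\subseteq A_0\otimes C$. Moreover
$$\|\delta(q_n)(1\otimes c)\|^2=\|(1\otimes c)U_n(q_n\otimes1)\|^2=\Big\|\sum_it_{n,i}\,\lambda_{g_{n,i}}^*c^2\lambda_{g_{n,i}}\Big\|<\frac1n.$$
Since $cC$ is dense in $C$, we get $\delta(q)(1\otimes C)\subseteq A_0\otimes C$. Therefore
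$$\delta(A)(1\otimes C)\subseteq(A_0+\mathbb C1)\otimes C.\tag{3.1}$$

So $\delta$ is a unital injective $*$-homomorphism into $M(A\otimes C)$. The coaction identity follows from $(\iota\otimes\Delta)U=U_{12}U_{13}$. Every $u\in A(G)$ has the form $u'(\,\cdot\,c')$ with $c'\in C$. So by (3.1) all slices lie in $A_0+\mathbb C1$, and $\delta$ is degenerate. $\square$

One also considers *full* coactions, where $C$ is replaced by $C^*(G)$. These can be degenerate even for discrete groups, the case left open in [K-Q].

**3.4 Example** Let $\Gamma$ be an infinite simple discrete group with property (T), see [C-R]. It is finitely generated, so by Malcev's theorem its finite-dimensional unitary representations are trivial. Let $p\in C^*(\Gamma)$ be the Kazhdan projection, and let $\delta$ be the coproduct of $C^*(\Gamma)$.

Take a faithful representation $\pi$ of $C^*(\Gamma)$. An invariant vector of $\pi\otimes\pi$ is a Hilbert-Schmidt intertwiner from $\bar\pi$ to $\pi$. It is therefore supported on finite-dimensional subrepresentations, and these are trivial. Hence $\delta(p)=p\otimes p$ in the minimal tensor product.

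So $\delta$ restricts to a unital injective coaction on $A=\mathbb C1+\mathbb Cp$. The space $[\delta(A)(1\otimes C^*(\Gamma))]$ equals $1\otimes C^*(\Gamma)+\mathbb C\,p\otimes p$, which does not contain $p\otimes(1-p)$. The coaction is degenerate.

## 4. Conclusions and further remarks

Fullness of the coproduct follows from faithful integrals for multiplier Hopf algebras and for von Neumann algebras. By Theorem 1.5 it does not follow for C\*-algebras. In our examples the integrals do produce a quantum group, but it lives on a proper subalgebra. The same examples concern the programme of [K-VD]. Any C\*-algebraic definition of a quantum groupoid that reduces to [K-V1] for a trivial base needs an axiom beyond the invariant weights.

The reason is the absence of a bounded counit. If $f(st)$ is continuous on $G\times G$, we see that $f$ is continuous by putting $t=e$. Proposition 1.4 shows how badly this fails on the dual side. Proposition 2.2 shows that an open normal amenable subgroup can take over the role of the counit.

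Two questions are not settled here.

First, Theorem 3.3 covers all second countable groups, but Theorem 2.8 is a complete characterization only for Lie groups. We have not decided the case of a group that has a non-open amenable radical and lacks the decay property. By Proposition 2.5, such a group has an amenable identity component. We expect the theorem to fail for these groups too.

Second, the C\*-forms that violate the density conditions here have no identity. We do not know whether a unital C\*-bialgebra with a faithful invariant state must be a compact quantum group.

## Appendix A. Positive convolution operators

Here we prove the result used in Proposition 2.6. Two estimates are needed.

**A.1 Lemma** Let $c\in\mathcal P$, $d=c\otimes c$ and $y=\lambda(f)\in\mathcal P$. Then
$$\|d^*\Delta(y)d\|\le\|c\|^2\|y\|\sup_{h\in\operatorname{supp}f}\|c^*\lambda_hc\|.$$

**Proof**: Put $T_h=c^*\lambda_hc$. For $\zeta\in L^2(G;L^2(G))$ let $|\zeta|\in L^2(G)$ be the function $s\mapsto\|\zeta(s)\|$. As $T_h$ is convolution by a positive function,
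$$|\langle(T_h\otimes T_h)\zeta,\zeta'\rangle|\le\|T_h\|\,\langle T_h|\zeta|,|\zeta'|\rangle.$$
Multiply by $f(h)$, integrate, and use $\int f(h)T_h\,dh=c^*yc$. $\square$

**A.2 Lemma** Let $b=\lambda(f)$ have norm one and be the square of a self-adjoint element of $\mathcal P$. Then there are numbers $\kappa_m>0$, for $m\ge2$, such that $\kappa_m^{1/m}\to1$ and $\kappa_mb\preceq b^{2m+3}$.

**Proof**: Write $f_m$ for the $m$-th convolution power of $f$. The set $U=\{f>0\}$ is a symmetric open neighbourhood of $e$, so $\overline U\subseteq U^2$. The function $f_4$ is positive on $U^4$, which contains the compact set $\overline U\,\overline U$. Hence there is $\kappa>0$ with
$$f_4(us)\ge\kappa f(u)\qquad\text{for all } u\in G,\ s\in\overline U.$$
Convolving on the left with $f_{m-1}$ gives $f_{m+3}(us)\ge\kappa f_m(u)$. Since $b$ is self-adjoint, we get for $s\in\overline U$ that
$$f_{2m+3}(s)=\int f_m(u)f_{m+3}(us)\,du\ge\kappa\|f_m\|_2^2.$$
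So we can take $\kappa_m=\kappa\|f_m\|_2^2/\|f\|_\infty$.

Let $0<\eta<1$ and let $E$ be the spectral projection of $b$ for $[1-\eta,1]$. Then $\lambda(Ef)=Eb\neq0$, so $Ef\neq0$. From $f_m=b^{m-1}f$ we get
$$(1-\eta)^{m-1}\|Ef\|_2\le\|f_m\|_2\le\|f\|_2.$$
As $\eta$ is arbitrary, $\kappa_m^{1/m}\to1$. $\square$

**A.3 Proposition** Assume that $G$ has the decay property. Let $b$ be as in Lemma A.2, let $c\in\mathcal P$, $d=c\otimes c$ and $\varepsilon>0$. Then there is a self-adjoint $y\in\mathcal P$ of norm one such that
$$\|(1-b)y\|\le\varepsilon\qquad\text{and}\qquad\|d^*\Delta(y)d\|\le\varepsilon.$$

**Proof**: We may assume that $\varepsilon<1$. Put $\eta=\varepsilon/2$. By Lemma A.2 we can fix $m$ with $(1-\eta)^{2m+2}\le\eta\kappa_m^2$. Put $a=b^{2m+3}$. For $g\in G$ let
$$z=\lambda_g+\lambda_g^*\qquad\text{and}\qquad y=aza/\|aza\|.$$
Then $y$ is a self-adjoint element of $\mathcal P$ of norm one. By monotonicity, $\|aza\|\ge\kappa_m^2\|bzb\|$.

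Let $E$ be the spectral projection of $b$ for $[1-\eta,1]$. Splitting $1-b$ along $E$ and $1-E$, we find
$$\|(1-b)aza\|\le\eta\|aza\|+(1-\eta)^{2m+2}\|bzb\|\le2\eta\|aza\|.$$
So the first inequality holds *for every* $g$.

It remains to choose $g$. Let $Q$ be the support of $f_{2m+3}$, which is compact and symmetric. Choose $c_Q\in\mathcal P$ with $\lambda_qc\preceq c_Q$ for all $q\in Q$. The function that defines $y$ is supported in $QgQ\cup Qg^{-1}Q$. For $h$ in this set, monotonicity gives
$$\|c^*\lambda_hc\|\le\|c_Q^*\lambda_gc_Q\|.$$
By the decay property we can choose $g$ with $\|c\|^2\|c_Q^*\lambda_gc_Q\|\le\varepsilon$. Lemma A.1 then gives the second inequality. $\square$
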